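\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{\bf\Large Colourings and the Betti Numbers of Independence Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $b(G)$ be the sum of the reduced Betti numbers of the independence complex of a graph $G$. Zhang and Wu proved the Kalai--Meshulam conjecture that the minimal graphs with $b(G)\ge2$ are the cycles of length divisible by three. We treat every threshold $k$. Put $m=k(k+1)/2$. We prove that all induced subgraphs of $G$ have $b<k$ if and only if the staircase representation of the symmetric group $S_m$ is absent from the homology of their complexes of $m$-colourings. It follows that a total Betti number of at least $k$ is always witnessed by an $m$-colourable induced subgraph, whose order is bounded in terms of $k$ and the dimensions of the homology classes. Both statements hold for arbitrary simplicial complexes. For $k=2$ they give a short proof of the Kalai--Meshulam conjecture. We also restrict the minimal counterexamples to the conjecture that ternary graphs are $3$-colourable, which remains open.
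\end{abstract}

\section{Introduction}

The independent sets of a graph $G$ form a simplicial complex $I(G)$, its \textit{independence complex}. For a finite simplicial complex $K$, write $b(K)$ for the total dimension of its reduced rational homology, and put $b(G)=b(I(G))$. Every complex contains the empty face, and $b(\{\emptyset\})=1$. A graph is \textit{ternary} when the length of each of its induced cycles is not a multiple of three. The following statement was conjectured by Kalai and Meshulam.

\begin{thm}[Zhang and Wu \cite{ZW}]\label{thm:ZW}
Every ternary graph $G$ satisfies $b(G)\le1$.
\end{thm}

The corresponding bound on the Euler characteristic is due to Chudnovsky, Scott, Seymour and Spirkl \cite{CSSS}. Kim \cite{Kim22} later showed that $I(G)$ is contractible or homotopy equivalent to a sphere. Since $b(C_{3t})=2$, Theorem~\ref{thm:ZW} identifies the graphs with $b\ge2$ that are minimal under taking induced subgraphs.

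It is natural to ask what replaces this theorem when $2$ is replaced by a larger threshold $k$. Already for $k=3$ the minimal graphs include $K_4$, the disjoint union of two cycles of length divisible by three, and the wheel with rim $C_{3t}$, which has homology in two dimensions when $t\ge2$. The proofs in \cite{CSSS,ZW} construct a $3$-colouring of a minimal counterexample by a case analysis that relies on all smaller graphs having $b\le1$. We show that such a colouring exists for a reason that applies to every $k$, and to every simplicial complex.

Let $K$ be a complex with vertex set $V$, and let $K[S]$ be the subcomplex induced on $S\subseteq V$. We call $K$ \textit{$m$-colourable} if $V$ is a union of $m$ faces. For $K=I(G)$ this says that $\chi(G)\le m$.

\begin{thm}\label{thm:witness}
Let $k\ge2$ and $m=k(k+1)/2$. Suppose that $K$ has $k$ linearly independent reduced homology classes, of dimensions $d_1\le\dots\le d_k$. Then there is a set $S\subseteq V$ such that $b(K[S])\ge k$, the complex $K[S]$ is $m$-colourable, and
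\[
|S|\le\sum_{i=1}^k(k+1-i)(d_i+1).
\]
\end{thm}

In particular, if $b(H)<k$ for all $m$-colourable induced subgraphs $H$ of a graph $G$, then $b(G)<k$. For $k=2$ the number of colours cannot be lowered, as the triangle shows. The bound $|S|\le2d_1+d_2+3$ is attained by $I(C_{3t})$, and also by the boundary of a simplex together with an isolated point.

Theorem~\ref{thm:witness} comes from an exact characterization. A \textit{multicolouring} of $K$ gives each vertex $v$ a nonempty set $\eta(v)\subseteq[m]$, so that the vertices receiving any one colour form a face. Regard $\eta$ as the product of the simplices on the sets $\eta(v)$. These cells form the \textit{colouring complex} $X_m(K)$, on which $S_m$ acts by permuting the colours. For $K=I(G)$ it is Lov\'asz's complex $\operatorname{Hom}(G,K_m)$. When $m=k(k+1)/2$, the \textit{staircase representation} is the irreducible representation of $S_m$ indexed by the partition $(k,k-1,\dots,1)$.

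\begin{thm}[Main Theorem]\label{thm:main}
Let $k\ge2$ and $m=k(k+1)/2$. The following are equivalent for a simplicial complex $K$ on $V$.
\begin{enumerate}
\item $b(K[S])<k$ for every $S\subseteq V$.
\item For every $U\subseteq V$, the staircase representation does not occur in $H_*(X_m(K[U]);\Q)$.
\end{enumerate}
\end{thm}

For $k=2$, the second condition says that a cyclic shift of the three colours acts trivially on homology. In a ternary graph this shift can be carried out one vertex at a time, and Theorem~\ref{thm:ZW} follows at once.

For general $k$, the closest earlier result known to us is the theorem of Scott and Seymour \cite{SS}: if all induced subgraphs of $G$ have $b<k$, then $\chi(G)$ is bounded in terms of $k$. This bounds the chromatic number of the minimal graphs with $b\ge k$, though by a far larger function, and it does not address their order or complexes that are not flag. Upper bounds on $b(G)$ in terms of disjoint cycles were given by Engstr\"om \cite{En} and Kim \cite{Kim24}. We do not know whether $k+1$ colours suffice in Theorem~\ref{thm:witness}. The graph $K_{k+1}$ shows that fewer do not.

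The main open problem about ternary graphs is whether they are all $3$-colourable \cite{CSSS}. Bonamy, Charbit and Thomass\'e \cite{BCT} proved that their chromatic number is bounded. \emph{We do not settle this problem.} Our methods give only the following restrictions on a counterexample.

\begin{thm}\label{thm:critical}
Let $G$ be a ternary graph that is not $3$-colourable, although all its proper induced subgraphs are. Then:
\begin{enumerate}
\item every vertex has degree at least four;
\item no cutset of $G$ induces a complete bipartite graph with both sides nonempty;
\item every vertex lies on at least three induced cycles of length $1$ modulo $3$;
\item every vertex is at distance at least three from some other vertex.
\end{enumerate}
\end{thm}

The idea behind the Main Theorem is easiest to see for Euler characteristics. Put
\[
f(S)=\sum_{F\in K[S]}(-1)^{|F|},
\]
and suppose that $|f(V)|\ge k$ while $|f(S)|<k$ for all proper subsets $S$. View $\prod_{|j|<k}(f-j)$ as a multilinear polynomial in the indicator variables of $S$. It vanishes except at $S=V$, so it is a nonzero multiple of the product of all the variables. Each of its monomials is indexed by a union of $2k-1$ faces, so $K$ is $(2k-1)$-colourable. To pass to Betti numbers, we replace powers of $f$ by tensor powers of the chain complex, and the polynomial by an idempotent of $\Q[S_m]$.

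The ingredients have precedents. The filtration of Section~\ref{sec:col} is the one that Babson and Kozlov \cite{BK} use for $\operatorname{Hom}_+$ complexes. Lemma~\ref{lem:stair} is a case of the hook theorem of Berele and Regev \cite{BR}. Detecting dimension by such idempotents appears in J.~Smith's construction in stable homotopy theory \cite[Appendix C]{Rav} and in Deligne's work on tensor categories \cite{Del}. The orientation and the height functions attached to a $3$-colouring are standard in the study of recolouring \cite{CHJ}. The homotopy types of the complexes $\operatorname{Hom}(G,C_n)$ were determined in \cite{FIKNS}.

\section{Colouring Complexes}\label{sec:col}

All homology has rational coefficients. Let $C(K)$ be the augmented chain complex of $K$, graded so that a face $F$ has degree $|F|$, and let $H(K)$ be its homology. A reduced class of dimension $d$ therefore has degree $d+1$, and $\dim H(K)=b(K)$.

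It is convenient to realize $C(K)$ inside the exterior algebra $\Lambda(\Q^V)$, as the span of the monomials indexed by faces. The differential is the odd derivation sending each generator to $1$. Then
\[
C(K)^{\otimes m}\subseteq\Lambda(\Q^{V\times[m]})
\]
is spanned by the monomials indexed by $m$-tuples $(F_1,\dots,F_m)$ of faces. The group $S_m$ acts by permuting the second coordinate, and this action commutes with the differential. It is the usual action on a tensor power, in which exchanging two factors of odd degree introduces a sign. By the K\"unneth formula, the homology of $C(K)^{\otimes m}$ is $H(K)^{\otimes m}$ as a graded representation of $S_m$.

The \textit{support} of $(F_1,\dots,F_m)$ is $F_1\cup\dots\cup F_m$. The differential does not enlarge supports. Hence the monomials with support of size at most $p$ span an invariant subcomplex $\Phi_p$, and
\begin{equation}\label{eq:filt}
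\Phi_p/\Phi_{p-1}=\bigoplus_{|U|=p}D(U),
\end{equation}
where $D(U)$ has a basis consisting of the monomials with support exactly $U$.

\begin{prop}\label{prop:cells}
For every $U\subseteq V$ and every $j$, there is an isomorphism of representations
\[
H_j(D(U))\cong H_{j-|U|}(X_m(K[U])).
\]
\end{prop}

\begin{proof}
Regroup the generators by their first coordinate, so that
\[
\Lambda(\Q^{U\times[m]})=\bigotimes_{v\in U}\Lambda(\Q^{[m]}).
\]
Discarding the monomials that miss some vertex of $U$ replaces each factor by $\Lambda(\Q^{[m]})/\Q$. This quotient is the unaugmented chain complex of the simplex on $[m]$, with degrees raised by one. The tensor product is thus the cellular chain complex of a product of $|U|$ simplices, with degrees raised by $|U|$ and with the diagonal action of $S_m$.

A monomial $(F_1,\dots,F_m)$ corresponds to the cell $\eta(v)=\{i:v\in F_i\}$. So the basis of $D(U)$ corresponds exactly to the cells of $X_m(K[U])$. For $U=\emptyset$ the colouring complex is a point.
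\end{proof}

If $e\in\Q[S_m]$ is an idempotent, then $M\mapsto eM$ is an exact functor on representations, so it commutes with taking homology. The next lemma passes information in both directions between $K$ and its colouring complexes.

\begin{lem}\label{lem:transfer}
Let $e\in\Q[S_m]$ be an idempotent.
\begin{enumerate}
\item If $eH(K)^{\otimes m}$ is nonzero in degree $j$, then $eH_{j-|U|}(X_m(K[U]))\ne0$ for some $U\subseteq V$.
\item If $eH(K[S])^{\otimes m}=0$ for every proper subset $S$ of $V$, then for all $j$
\[
\bigl(eH(K)^{\otimes m}\bigr)_j\cong eH_{j-|V|}(X_m(K)).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $n=|V|$, so that $\Phi_n=C(K)^{\otimes m}$ and $\Phi_{-1}=0$.

For the first part, suppose that $H_j(eD(U))=0$ for all $U$. By \eqref{eq:filt} and the long exact sequences of the pairs $(e\Phi_p,e\Phi_{p-1})$, induction on $p$ gives $H_j(e\Phi_p)=0$ for all $p$. Taking $p=n$ contradicts the hypothesis. So some $H_j(eD(U))$ is nonzero, and Proposition~\ref{prop:cells} applies.

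We prove the second part by induction on $n$. Let $U$ be a proper subset of $V$. The inductive hypothesis applies to $K[U]$, and $eH(K[U])^{\otimes m}=0$. Hence $eD(U)$ is acyclic, by Proposition~\ref{prop:cells}. It follows from \eqref{eq:filt} that $e\Phi_{n-1}$ is acyclic. (When $n=0$ it is zero.) The quotient map $e\Phi_n\to eD(V)$ is therefore an isomorphism on homology.
\end{proof}

\section{Proof of the Main Theorem}

Throughout this section $k\ge2$ and $m=k(k+1)/2$. Write $\delta_j$ for the partition $(j,j-1,\dots,1)$. Let $e$ be the central idempotent of $\Q[S_m]$ that projects onto the isotypic component of $\delta_k$.

We need an operation on graded vector spaces that vanishes exactly when the total dimension is below $k$. An exterior power will not do, since it behaves as a symmetric power on elements of odd degree. The staircase works because it treats the two parities alike.

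We use Pieri's rule \cite[I.5]{Mac} in the following form. Let $\mu$ be a partition of $a$, and induce from $S_a\times S_c$ to $S_{a+c}$ the product of the irreducible representation $\mu$ and the trivial representation. The result is the sum of all $\lambda$ obtained from $\mu$ by adding $c$ boxes with no two in one column, that is, a \textit{horizontal strip}. With the sign representation in place of the trivial one, we add instead a \textit{vertical strip}, with no two boxes in one row.

\begin{lem}\label{lem:stair}
Let $W$ be a finite-dimensional graded vector space over $\Q$.
\begin{enumerate}
\item If $\dim W<k$, then $eW^{\otimes m}=0$.
\item If $W$ has linearly independent homogeneous elements of degrees $r_1,\dots,r_k$, then $eW^{\otimes m}$ is nonzero in degree $\sum_{i=1}^k(k+1-i)r_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a homogeneous basis $w_1,\dots,w_s$ of $W$. For nonnegative integers with $c_1+\dots+c_s=m$, let $M(c_1,\dots,c_s)$ be the span of the basic tensors in which each $w_i$ occurs exactly $c_i$ times. The space $W^{\otimes m}$ is the direct sum of these subrepresentations. Each is induced from a one-dimensional representation of $S_{c_1}\times\dots\times S_{c_s}$, whose $i$-th factor is trivial if $w_i$ has even degree and is the sign if $w_i$ has odd degree.

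By Pieri's rule, the constituents of $M(c_1,\dots,c_s)$ are the diagrams that can be built from the empty diagram by adding strips of sizes $c_1,\dots,c_s$, each horizontal or vertical according to that parity. The strips may be added in any prescribed order.

Suppose that $\lambda$ contains $\delta_j$, and that $\mu$ is obtained from $\lambda$ by removing one strip. If the strip is horizontal, then $\mu_i\ge\lambda_{i+1}\ge j-i$. If it is vertical, then $\mu_i\ge\lambda_i-1\ge j-i$. In both cases $\mu$ contains $\delta_{j-1}$. At least $k$ strips are therefore needed to build $\delta_k$, which proves the first part.

For the second part, let $w_1,\dots,w_k$ be the given elements. Take $c_i=k+1-i$ for $i\le k$, and $c_i=0$ for $i>k$. The $j$ boxes of $\delta_j$ outside $\delta_{j-1}$ lie in different rows and different columns, so they form both a horizontal and a vertical strip. Adding the strips in order of increasing size shows that $\delta_k$ occurs in $M(c_1,\dots,c_s)$, whatever the parities are. This subspace has the stated degree.
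\end{proof}

Applied to $W=H(L)$ for a simplicial complex $L$, the lemma gives
\begin{equation}\label{eq:detect}
eH(L)^{\otimes m}=0\quad\Longleftrightarrow\quad b(L)<k.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume the first condition, and let $U\subseteq V$. By \eqref{eq:detect}, we have $eH(K[S])^{\otimes m}=0$ for every $S\subseteq U$, including $S=U$. The second part of Lemma~\ref{lem:transfer}, applied to $K[U]$, gives $eH_*(X_m(K[U]))=0$.

Conversely, suppose that $b(K[S])\ge k$ for some $S$. Then $eH(K[S])^{\otimes m}\ne0$ by \eqref{eq:detect}. The first part of Lemma~\ref{lem:transfer}, applied to $K[S]$, gives a set $U\subseteq S$ with $eH_*(X_m(K[U]))\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:witness}]
Put $j=\sum_i(k+1-i)(d_i+1)$. By Lemma~\ref{lem:stair}, the space $eH(K)^{\otimes m}$ is nonzero in degree $j$. By Lemma~\ref{lem:transfer}, some $U\subseteq V$ satisfies
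\[
eH_{j-|U|}(X_m(K[U]))\ne0.
\]
This has three consequences. A cell complex has no homology in negative dimensions, so $|U|\le j$. The complex $X_m(K[U])$ is nonempty, so $K[U]$ is $m$-colourable. Finally, Theorem~\ref{thm:main} applied to $K[U]$ gives a set $S\subseteq U$ with $b(K[S])\ge k$. The first two properties pass from $U$ to $S$.
\end{proof}

For a minimal complex we obtain more. Suppose that $b(K)\ge k$ and that every proper induced subcomplex has $b<k$. By \eqref{eq:detect} and the second part of Lemma~\ref{lem:transfer}, the staircase part of $H_*(X_m(K))$ is then isomorphic to $eH(K)^{\otimes m}$, with degrees lowered by $|V|$.

\section{Ternary Graphs}

We take the three colours to be the elements of $\Z/3\Z$. Given a proper $3$-colouring of a graph, orient each edge $uv$ from $u$ to $v$ when the colour of $v$ is one more than that of $u$. The following observation is well known; see \cite{CSSS}.

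\begin{prop}\label{prop:acyclic}
For every $3$-colouring of a ternary graph, this orientation is acyclic.
\end{prop}

\begin{proof}
The length of a directed cycle is divisible by three. A shortest directed cycle is induced, because a chord in either direction would produce a shorter one.
\end{proof}

Let $\rho\in S_3$ add $1$ to every colour.

\begin{lem}\label{lem:rotate}
If $G$ is ternary, then $\rho$ acts as the identity on $H_*(X_3(I(G)))$.
\end{lem}

\begin{proof}
Write $X=X_3(I(G))$. An isolated vertex contributes a solid triangle as a factor of $X$, and projecting this factor away is an equivariant homotopy equivalence. So we may assume that $G$ has no isolated vertex. Each vertex then receives at most two colours in any cell. Identifying $\{c,c+1\}$ with the arc $[c,c+1]$ makes $X$ a cubical subcomplex of $(\R/3\Z)^V$. The map $\rho$ becomes translation by the all-ones vector $\mathbf 1$.

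Fix a cell $\eta$, and lift it to a cube $\prod_v[p_v,q_v]$ in $\R^V$ with $q_v-p_v\in\{0,1\}$. For adjacent $u$ and $v$, at most one of the two receives two colours. So as $x$ ranges over the vertices of the cube, $x_v-x_u$ takes one value or two consecutive values, none divisible by three. Hence there is a multiple $a_{uv}$ of three such that every vertex $x$ of the cube satisfies
\begin{equation}\label{eq:height}
x_v-x_u-a_{uv}\in\{1,2\}.
\end{equation}

Let $P\subseteq\Z^V$ be the set of vectors satisfying \eqref{eq:height} for all adjacent $u$ and $v$. Every member of $P$ reduces modulo three to a proper colouring. For $y\le z$ in $P$, with the coordinatewise order, let $Y(y,z)$ be the union of the unit cubes, of all dimensions, whose vertices all lie in $\{x\in P:y\le x\le z\}$.

We claim that $Y(y,z)$ is contractible, and we argue by induction on $\sum_v(z_v-y_v)$. If $y=z$, it is a point. Otherwise put $A=\{v:y_v<z_v\}$, and orient $G$ according to the colouring $y$. If $u\to v$, then
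\[
y_v-y_u=a_{uv}+1\le z_v-z_u,
\]
so $u\in A$ implies $v\in A$. By Proposition~\ref{prop:acyclic}, the set $A$ therefore contains a vertex $v$ with no outgoing edge. Let $\varepsilon_v$ be the corresponding unit vector.

Consider $x\in P$ with $y\le x\le z$ and $x_v=y_v$. For each neighbour $u$ of $v$,
\[
x_v-x_u\le y_v-y_u=a_{uv}+1,
\]
and equality holds by \eqref{eq:height}. Thus $x+\varepsilon_v\in P$, and $x+\varepsilon_v\le z$. Consequently the part of $Y(y,z)$ with $x_v\le y_v+1$ consists of the product of its slice at $x_v=y_v$ with a unit interval, together with cubes lying in $x_v=y_v+1$. Collapsing the interval is a deformation retraction onto $Y(y+\varepsilon_v,z)$. This proves the claim.

Let $\Gamma(\eta)$ be the image of $Y(p,q+\mathbf 1)$ modulo three. It is a subcomplex of $X$, and it does not depend on the chosen lift. Each coordinate ranges over an interval of length at most two, so the reduction is injective and $\Gamma(\eta)$ is contractible. The complex $\Gamma(\eta)$ contains both $\eta$ and $\rho\eta$. If $\eta'$ is a face of $\eta$, we can lift it inside the same cube and obtain the same set $P$, so $\Gamma(\eta')\subseteq\Gamma(\eta)$.

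The identity and $\rho$ are thus carried by a common contractible carrier. They are homotopic by the carrier lemma \cite[Lemma 10.1]{Bj}, applied to the barycentric subdivision of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ZW}]
For $k=2$ we have $m=3$ and $e=(2-\rho-\rho^2)/3$. Induced subgraphs of a ternary graph are ternary, so by Lemma~\ref{lem:rotate} the idempotent $e$ annihilates the homology of all their colouring complexes. Theorem~\ref{thm:main} gives $b(G)<2$.
\end{proof}

For the last theorem we use partial rotations. Given a $3$-colouring and a vertex set $A$, let $R(A)$ be the set of vertices reachable from $A$ by directed paths, including $A$ itself. Every edge with exactly one end in $R(A)$ points into $R(A)$. So adding $1$ to the colours on $R(A)$ gives another proper colouring. We call this \textit{shifting} $A$.

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
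For each vertex $v$, the graph $G-v$ is $3$-colourable, and each of its $3$-colourings uses all three colours on $N(v)$.

(1) It follows that $v$ has at least three neighbours. Suppose that it has exactly three, and name them $x_0,x_1,x_2$ according to their colours in a colouring of $G-v$. By Proposition~\ref{prop:acyclic}, there is an index $i$, taken modulo three, with $x_{i+1}\notin R(\{x_i\})$. After shifting $\{x_i\}$, the vertices $x_i$ and $x_{i+1}$ have the same colour, a contradiction.

(2) Suppose that the cutset has sides $A$ and $B$. Then $G$ is the union of two proper induced subgraphs that intersect in $A\cup B$. It suffices to $3$-colour each of them with $A$ and $B$ both monochromatic, since the two colourings then agree after a permutation of the colours.

In any $3$-colouring, $A$ and $B$ use disjoint sets of colours, so one of them is monochromatic. Say that $B$ has colour $0$, and write $A=A_1\cup A_2$ according to colour. Every vertex of $A_2$ points to every vertex of $B$, and every vertex of $B$ points to every vertex of $A_1$. By Proposition~\ref{prop:acyclic}, $R(A_1)$ is disjoint from $A_2\cup B$. Shifting $A_1$ makes $A$ monochromatic and leaves $B$ unchanged.

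(3) Colour $G-v$, and let $N_i$ be the set of neighbours of $v$ with colour $i$. The set $R(N_i)$ meets $N(v)\setminus N_i$, since otherwise shifting $N_i$ would remove colour $i$ from $N(v)$. Take a shortest directed path from $N_i$ to $N(v)\setminus N_i$. Its interior avoids $N(v)$. It has no forward chord by minimality, and no backward chord by Proposition~\ref{prop:acyclic}. Together with $v$ it therefore forms an induced cycle.

If the path ended in $N_{i+1}$, this cycle would have length divisible by three. So it ends in $N_{i-1}$, and the cycle has length $1$ modulo $3$. The three values of $i$ give three different cycles.

(4) Suppose that every vertex is within distance two of $v$, and let $L$ be the set of vertices at distance exactly two. Since $G$ has no triangle, $N(v)$ is independent. If $G[L]$ were bipartite, we could give $N(v)$ one colour and $L\cup\{v\}$ the other two. So $G[L]$ has an induced odd cycle $x_1x_2\cdots x_n$, and $n\ge5$. Indices are read modulo $n$.

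Let $P_i=N(x_i)\cap N(v)$, which is nonempty. For each $i$, one of $P_i$ and $P_{i+2}$ contains the other. Indeed, vertices $p\in P_i\setminus P_{i+2}$ and $q\in P_{i+2}\setminus P_i$ would give the induced $6$-cycle $v\,p\,x_i\,x_{i+1}\,x_{i+2}\,q$.

Number the cycle so that $|P_3|$ is minimum. Then any $p\in P_3$ is adjacent to $x_1$ and $x_5$. Choose also $q\in P_2\cap P_4$. If $n=5$, then $p\,x_1\,x_5$ is a triangle. If $n>5$, then $p\,x_1\,x_2\,q\,x_4\,x_5$ is an induced $6$-cycle. Either outcome contradicts the assumption that $G$ is ternary.
\end{proof}

\end{document}
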